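\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
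\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\id}{Id}

\begin{document}

\title[Partial regularity for stochastic mean curvature flow]{Optimal Partial Regularity for a Stochastic Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$-dimensional hypersurfaces whose normal velocity is the sum of the mean curvature and a spatially constant white noise. Past singularities the evolution is defined by the level set method. For every closed initial set, and for noise intensities below an explicit threshold, we prove that the flow is almost surely a classical solution outside a closed set of locally finite $N$-dimensional parabolic Hausdorff measure. The exponent $N$ is optimal. Surfaces in three dimensions are smooth at almost every time. No convexity, multiplicity or genericity assumption is made. The proof combines a local regularity theorem, in which Cameron--Martin shifts exclude multiple sheets, with an It\^o inequality for the signed distance function.
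\end{abstract}

\maketitle

\section{Introduction}

\noindent A closed hypersurface that moves by mean curvature becomes singular in finite time. It can be continued as a varifold solution \cite{Bra} or as a level set solution \cite{ES1,CGG}, and one then wants to know how much of the continuation is smooth. Brakke's theorem \cite{Bra,KT} gives smoothness almost everywhere if the flow has unit density. This hypothesis holds for almost every level set \cite{ES4,Ilm94}, but it is hard to verify for a prescribed initial surface, since several sheets may come together. Sharp bounds on the singular set were obtained by White for mean convex hypersurfaces \cite{Whi}. For general surfaces in $\R^3$ higher multiplicity was excluded by Bamler and Kleiner \cite{BK}.

Random perturbations of the flow go back to the work of Kawasaki and Ohta on fluctuating phase boundaries \cite{KO}. The most studied model is the motion of hypersurfaces in $\R^{N+1}$ with outer normal displacement
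\begin{equation}\label{eq:model}
\kappa\,\dif t+\sigma\circ\dif W .
\end{equation}
Here $\kappa$ is the scalar mean curvature, negative on spheres, $\sigma>0$, and $W$ is a real Wiener process. The level set form of \eqref{eq:model} is
\begin{equation}\label{eq:level}
\dif u=|\nabla u|\diver\bigg(\frac{\nabla u}{|\nabla u|}\bigg)\dif t+\sigma|\nabla u|\circ\dif W .
\end{equation}

There are three kinds of results on this model. Classical solutions exist up to a stopping time, as shown by Funaki for convex curves \cite{Fun} and by Dirr, Luckhaus and Novaga in general \cite{DLN}. Xu and Zhou \cite{XZ} treat the short time problem for space dependent noise.

Global solutions of \eqref{eq:level} are provided by the pathwise viscosity theory of Lions and Souganidis \cite{LS98,LS20}. They have been used to study selection by noise \cite{SY} and large time behavior \cite{GGLS}. This theory yields a continuous function $u$ and gives no smoothness of its level sets. For related equations with a quadratic Hamiltonian, Gassiat and Gess \cite{GG} obtained bounds on second derivatives from the noise.

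Finally, there are energy methods for graphs. After the work of Es-Sarhir and von Renesse on curves \cite{EvR}, Hofmanov\'a, R\"oger and von Renesse \cite{HRR} constructed martingale solutions with finite area and square integrable mean curvature for $N=2$ and $\sigma^2<2$. Dabrock, Hofmanov\'a and R\"oger \cite{DHR} obtained solutions with square integrable second derivatives for Lipschitz graphs of any dimension. Graphs with other noises are treated in \cite{Dab,WZ}. The restriction to graphs excludes changes of topology.

As far as we know, no regularity theorem is available for \eqref{eq:model} after the first singular time. The deterministic theory does not apply perturbatively, because the noise is invariant under parabolic scaling and so persists in every blow-up. Moreover, as pointed out in \cite{HRR}, It\^o's formula adds terms to Huisken's monotonicity formula whose control is not evident.

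In this paper we prove a partial regularity theorem for \eqref{eq:model} in all dimensions, for all times and for every closed initial set. The space-time track of a smooth flow has parabolic dimension $N+2$. We show that the singular set has dimension at most $N$, which cannot be improved. For a smooth initial hypersurface, the expected $N$-dimensional measure of the singular set is bounded by a multiple of the initial area. The admissible noise intensities include the range of \cite{HRR}, and the mean curvature estimate proved there for two-dimensional graphs extends through the singularities. The multiplicity problem is resolved by the noise itself.

\section{Mathematical framework and main results}

Let $d=N+1\ge2$ and $\T=\R^d/L\mathbb Z^d$ with $L>0$. Sets and functions on $\T$ are identified with periodic ones on $\R^d$. Let $\Omega$ be the space of continuous paths $\omega:[0,\infty)\to\R$ with $\omega(0)=0$. We denote by $\Prob$ the law of $\sigma W$ on $\Omega$ and by $(\F_t)$ the completed canonical filtration. We put
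\[
s=\sigma^2/2,\qquad n=\max\{N,2\}.
\]
The parabolic length of $X=(x,t)$ is $\|X\|=\max\{|x|,|t|^{1/2}\}$, and $\Pa^k$ is the corresponding Hausdorff measure. Unless stated otherwise, constants $c,C>0$ depend only on $N$ and $\sigma$.

The signed distance function of a closed set $E$ is
\[
\sd_E(x)=\dist(x,E^c)-\dist(x,E),\qquad \dist(x,\emptyset)=\infty .
\]
Fix a closed set $E_0\subset\T$, different from $\emptyset$ and $\T$. For $\omega\in\Omega$ let $u^\omega$ be the pathwise viscosity solution of \eqref{eq:level}, with $\omega$ in place of $\sigma W$ and initial datum $\sd_{E_0}$. By \cite[Section 2]{LS20} it exists, is unique and depends continuously on $\omega$ for locally uniform convergence. For smooth $\omega$ it is the usual viscosity solution. The flow of $E_0$ is $E_t=\{u^\omega(\cdot,t)\ge0\}$. We write
\[
z(x,t)=z^\omega(x,t)=\sd_{E_t}(x),\qquad y(x,t)=z(x,t)-\omega(t),\qquad \Gamma_t=\{z(\cdot,t)=0\},
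\]
so that $\Gamma_t=\partial E_t$. Let $\Gamma$ be the closure of $\{z=0\}$ in $\T\times(0,\infty)$.

\begin{defin}\label{def:reg}
A point of $\Gamma$ is called regular if it has a space-time neighborhood in which
\begin{enumerate}
\item $z$ is finite and continuous, has continuous spatial derivatives of all orders, and $|\nabla z|=1$,
\item $y$ is continuously differentiable in time and
\begin{equation}\label{eq:classical}
\partial_ty=\trace\big[\D^2z\,(\id-z\,\D^2z)^{-1}\big].
\end{equation}
\end{enumerate}
The other points of $\Gamma$ form the singular set $\Sigma$. Its time slices are denoted by $\Sigma_t$, and $M_t=\Gamma_t\setminus\Sigma_t$.
\end{defin}

The set $\Sigma$ is closed in $\T\times(0,\infty)$. Each $M_t$ is a smooth embedded hypersurface with inner normal $\nu=\nabla z$ and mean curvature $\kappa=\Delta z$. On $M_t$ equation \eqref{eq:classical} reads $\dif z=\kappa\,\dif t+\sigma\,\dif W$. Thus near a regular point the flow is a classical solution of \eqref{eq:model} in the sense of \cite{DLN}. Our main result is the following.

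\begin{thm}\label{thm:main}
Let $0<\sigma^2<2n/(n-1)$ and assume one of the following:
\begin{itemize}
\item[(a)] $E_0$ is an arbitrary closed set, $t_0>0$ and $\A=|\T|\,t_0^{-1/2}$;
\item[(b)] $E_0$ is the closure of a smooth domain, $t_0=0$ and $\A=\Ha^N(\partial E_0)$.
\end{itemize}
Then
\begin{equation}\label{eq:main}
\E\,\Pa^N\big(\Sigma\cap\{t>t_0\}\big)+\E\int_{t_0}^\infty\!\!\int_{M_t}\kappa^2\,\dif\Ha^N\dif t\le C(N,\sigma)\,\A .
\end{equation}
In particular, $\Sigma$ has almost surely parabolic Hausdorff dimension at most $N$. If $N\ge2$, then almost surely $\Ha^{N-2}(\Sigma_t)<\infty$ for almost every $t$.
\end{thm}

For surfaces the last statement can be improved.

\begin{thm}\label{thm:surfaces}
Let $N=2$ and $0<\sigma<2$. For every closed $E_0$, the set $\{t>0:\Sigma_t=\emptyset\}$ is almost surely open and of full Lebesgue measure.
\end{thm}

For stronger noise we obtain regularity almost everywhere.

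\begin{thm}\label{thm:all}
For every $\sigma>0$ and every closed $E_0$, almost surely $\Pa^{N+2}(\Sigma)=0$, and $\Ha^N(\Sigma_t)=0$ for almost every $t$.
\end{thm}

The proof has three parts. In Section \ref{sec:local} we prove a local regularity theorem: if the front passes between two large balls that almost touch, then a little later it is smooth there with overwhelming probability. The scheme is an improvement of flatness, as in the work of De Giorgi and Savin \cite{Sav}. The difficulty is that a flat front may consist of many sheets. We show that a small positive shift of the path $\omega$ fills the space between these sheets and that a small negative shift empties it. By the Cameron--Martin theorem both shifts hardly change the law of the flow, so this space must have been very small.

In Section \ref{sec:est} we estimate how often there are no such balls. We apply an It\^o inequality to $\int e^{-|z|/R}\,\dif x$ and integrate along the normal rays of $M_t$, with a Jacobian comparison as in Heintze and Karcher \cite{HK}. Rays that meet the cut locus within distance $R$ give a negative contribution. A cut locus term also occurs in the It\^o--Tanaka formula for smooth domains of Arnaudon, Coulibaly-Pasquier and Miclo \cite{ACM}. For weak noise we need in addition a diffuse approximation, designed so that its energy identity contains a perfect square. That It\^o corrections can produce a Hessian bound was observed for graphs in \cite{DHR}.

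Section \ref{sec:size} joins the two parts by a covering argument in the spirit of Caffarelli, Kohn and Nirenberg \cite{CKN}.

\begin{rem}
The exponent $N$ in \eqref{eq:main} is optimal for all $N$ and $\sigma$. The slab $E_0=\{|x_d|\le L/4\}$ evolves as $E_t=\{|x_d|\le L/4+\omega(t)\}$ until $|\omega|$ reaches $L/4$. At this almost surely finite time the two faces collide, so $\Pa^N(\Sigma)\ge cL^N$.
\end{rem}

\begin{rem}
The constant in \eqref{eq:main} does not depend on $L$. Let $E_0\subset\R^{d}$ be compact and $L$ large. By \eqref{eq:supconv} below, its flow stays in $B_{L/4}$ as long as $|\omega|\le L/20$, and during that time it agrees with the flow on $\T$. Letting $L\to\infty$, we see that Theorem \ref{thm:main}(b) and all almost sure statements above hold for compact sets in $\R^{N+1}$.
\end{rem}

\begin{rem}
For $N\ge2$ the range of $\sigma$ is optimal for the curvature estimate. The radius of a sphere in $\R^{N+1}$ solves $\dif\varrho=-N\varrho^{-1}\dif t+\sigma\,\dif W$. The Green function of this diffusion behaves like $\varrho^{-N/s}$ at infinity, so $\E\int\varrho^{N-2}\dif t=\infty$ over its lifetime if $\sigma^2\ge2N/(N-1)$. We do not know whether the dimension bound of Theorem \ref{thm:main} remains true for such $\sigma$.
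\end{rem}

\section{The signed distance function}

We first collect the properties of the flow that will be used. Let $P_\tau=e^{\tau\Delta}$ be the heat semigroup on $\R^d$.

\begin{prop}\label{prop:Z}
The map $(\omega,x,t)\mapsto z^\omega(x,t)$ is Borel and depends on $\omega$ only through $\omega|_{[0,t]}$. There are $c_0,C_0>0$, depending on $N$, such that for all $\omega\in\Omega$ the following holds.
\begin{itemize}
\item[(Z1)] Either $z(\cdot,t)$ is $1$-Lipschitz and $|z(\cdot,t)|=\dist(\cdot,\Gamma_t)$, or $z(\cdot,t)\equiv\pm\infty$. In the second case $z$ keeps this value at later times.
\item[(Z2)] If $k\in\Omega$ and $k\ge0$, then $z^{\omega+k}(x,t)\ge z^\omega(x,t)+k(t)$.
\item[(Z3)] If $0<R\le z(x,t)<\infty$, $0<\tau\le c_0R^2$ and $\osc_{[t,t+\tau]}\omega\le R/4$, then $z(x,t+\tau)\ge R/2$ and
\begin{align}
y(x,t+\tau)&\ge y(x,t)-2N\tau/R,\label{eq:ball}\\
y(x,t+\tau)&\ge \big(P_\tau y(\cdot,t)\big)(x)-C_0Re^{-c_0R^2/\tau}.\label{eq:heat}
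\end{align}
The same statement holds with $(-z,-y)$ in place of $(z,y)$.
\end{itemize}
\end{prop}

\begin{proof}
The first assertion and (Z1) follow from the construction and from comparison with constants.

Let $k\ge0$ be continuous and $\omega'=\omega+k-k(0)$. We claim that
\begin{equation}\label{eq:supconv}
\max_{|e|\le1}u^\omega(x+k(t)e,t)\le u^{\omega'}(x,t)+k(0).
\end{equation}
By continuity we may assume that $\omega,k$ are smooth and $k>0$. Let $\phi$ touch the left-hand side from above at $(x,t)$, and let $e$ be a maximizer there. Then $\phi(\cdot-k(\cdot)e,\cdot)$ touches $u^\omega$ from above. Moreover, $x$ minimizes $\phi(\cdot,t)$ on the closed ball of radius $k(t)$ about $x+k(t)e$, so $e\cdot\nabla\phi=|\nabla\phi|$. Hence the left-hand side is a subsolution for the path $\omega'$. Since $u^\omega(\cdot,0)$ is $1$-Lipschitz, the comparison principle gives \eqref{eq:supconv}. If $k(0)=0$, it says that $E^{\omega+k}_t$ contains the closed $k(t)$-neighborhood of $E_t^\omega$, which implies (Z2). It also gives
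\begin{equation}\label{eq:stab}
|u^\omega(x,t)-u^{\omega'}(x,t)|\le\sup\nolimits_{[0,t]}|\omega-\omega'|\qquad\text{for all }\omega,\omega'\in\Omega .
\end{equation}

For (Z3) let first $\omega$ be smooth, $a\in\R$ and $D(x,t)=\dist(x,\{u(\cdot,t)\le a\})$. By \cite[Theorem 3.1]{BSS}, see also \cite{ESS} and \cite[Section 2]{LS20}, $D$ is lower semicontinuous and satisfies in the viscosity sense
\begin{equation}\label{eq:BSS}
\partial_tD-\Delta D\ge\dot\omega\qquad\text{in }\{0<D<\infty\}.
\end{equation}
Assume $0.99R\le D(x,t)<\infty$ and $\osc_{[t,t+\tau]}\omega\le R/3$. Comparison with balls gives $D(x,\cdot)\ge\varrho$, where $\dot\varrho=\dot\omega-N/\varrho$ and $\varrho(t)=D(x,t)$. For small $c_0$ we have $\varrho\ge R/2$ on $[t,t+\tau]$, and \eqref{eq:ball} follows for $D-\omega$.

Consequently $D-\omega$ is supercaloric in $B_{R/4}(x)\times(t,t+\tau]$, unless $D$ becomes infinite, in which case there is nothing to prove. On the lateral boundary, $D-\omega$ lies above the caloric extension of its values at time $t$, up to an error $CR$. The caloric measure of this boundary is at most $Ce^{-cR^2/\tau}$. This proves \eqref{eq:heat} for $D-\omega$.

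For general $\omega$ choose smooth $\omega_j$ with $|\omega_j-\omega|\le1/j$. By \eqref{eq:stab}, the distance to $\{u^{\omega_j}(\cdot,t)\le-2/j\}$ converges to $\max\{z(\cdot,t),0\}$ for every $t$, and we pass to the limit. For $-z$ we use the distance to $\{u^{\omega_j}(\cdot,t)\ge-1/j\}$.
\end{proof}

We call any family $z^\omega:\R^d\times[0,\infty)\to[-\infty,\infty]$ with the properties in Proposition \ref{prop:Z} \emph{admissible}, and we define $y,\Gamma,\Sigma$ for it as before. Admissibility is preserved by rigid motions, by parabolic scaling and by the reflection $z^\omega\mapsto-z^{-\omega}$. It is also preserved by \emph{restarting} at a time $t$, that is, by fixing $\omega|_{[0,t]}$ and regarding $z(\cdot,t+\cdot)$ as a function of $\omega(t+\cdot)-\omega(t)$. The law of the path is $\Prob$ after each of these operations. In particular, an estimate for admissible families can be applied conditionally on $\F_t$. By the measurable projection theorem, all sets below are measurable for the completed measures.

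\begin{lemma}\label{lem:anti}
If $z$ satisfies {\rm(Z2)}, then for all $x$, $t>0$ and $a\le b$
\[
\Prob\big(a\le z(x,t)\le b\big)\le\frac{b-a}{\sigma\sqrt{2\pi t}} .
\]
\end{lemma}

\begin{proof}
On $[0,t]$ write $\omega$ as the sum of a bridge and the independent linear path with endpoint $\xi=\omega(t)$. Fix the bridge. By (Z2), the set of $\xi$ for which $z(x,t)\in[a,b]$ has diameter at most $b-a$.
\end{proof}

\section{Local regularity}\label{sec:local}

In this section $\sigma>0$ is arbitrary. Its first aim is the following result.

\begin{thm}\label{thm:eps}
There is $\alpha=\alpha(N)\in(0,1)$ with the following property. Let $z$ be admissible, $0<r\le R$, $|e|=1$, and assume
\[
z(Re,0)\ge R-r^2/R,\qquad z(-Re,0)\le-R+r^2/R .
\]
Then for every $m\in\mathbb N$
\[
\Prob\Big(\Sigma\cap\big(B_{r(R/r)^\alpha}\times[r^2,2r^2]\big)\ne\emptyset\Big)\le C(N,\sigma,m)\,(r/R)^m .
\]
\end{thm}

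\subsection{Caloric approximation}

We write $x=(x',x_d)$, denote the heat semigroup on $\R^N$ by $P'_\tau$, and fix $\mu=10^{-8}/N$.

\begin{prop}\label{prop:step}
Let $m\in\mathbb N$, let $\eps>0$ be small depending on $N,\sigma,m$, and put $T=\eps^\mu$. Let $z$ be admissible with $|z(x,0)-x_d|\le\eps$ on $B_1$. Then, outside an event of probability $2\eps^m$, there is a solution $f$ of the heat equation on $\R^N\times(T/4,\infty)$ with $|f|\le2\eps$ and
\[
|y(x,t)-x_d-f(x',t)|\le\eps^{11/10}\qquad\text{on }B_{1/20}\times[T/2,4T].
\]
\end{prop}

\begin{proof}
Put $w=y-x_d$. By (Z1), $w$ is nonincreasing in $x_d$. Let
\[
h=\eps^{1/4},\qquad\tau_*=\eps^{2/3},\qquad t_j=\frac{jT}{40m}\quad(0\le j\le10m).
\]
Let $G$ be the event that $|\omega|\le10^{-3}$ on $[0,4T]$ and $\osc_{[t_j,t_j+\tau_*]}\omega\le h/20$ for all $j$. Then $\Prob(G^c)\le\eps^m$.

{\em Step 1: Comparison with the heat flow.} Let $R\in[h/2,1/4]$ and
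\[
|a+\omega(t)|\le R/10,\qquad\osc_{[t,t+\tau]}\omega\le R/10,\qquad\tau\le\eps^{\mu/2}R^2 .
\]
Suppose that $f_1,f_2:\R^N\to[-3\eps,3\eps]$ satisfy $f_1(x')\le w(x,t)\le f_2(x')$ whenever $|x'-x_0'|\le R$ and $|x_d-a|\le2R$. Then
\begin{equation}\label{eq:box}
P'_\tau f_1(x_0')-\eps^2\le w(x_0',x_d,t+\tau)\le P'_\tau f_2(x_0')+\eps^2\qquad\text{for }|x_d-a|\le R .
\end{equation}
Indeed, $z(x_0',a+R,t)\ge R/2$, so \eqref{eq:heat} applies at this point. Since $w$ is Lipschitz, its values outside the box contribute at most $Ce^{-cR^2/\tau}$. This gives the lower bound for $x_d=a+R$. The upper bound for $x_d=a-R$ is symmetric, and monotonicity in $x_d$ yields \eqref{eq:box}.

Taking $t=a=0$ and $R=1/4$, we obtain on $G$
\begin{equation}\label{eq:strip}
|w|\le2\eps\qquad\text{for }|x'|\le1/2,\ |x_d|\le1/4,\ 0\le t\le4T .
\end{equation}

{\em Step 2: Shifting the path.} Let $\pi$ be the truncation to $[-2\eps,2\eps]$. For $j\ge1$ and $|x'|\le1/2$ define
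\[
\overline f_j(x')=\pi\big(z(x',-\omega(t_j)-h,t_j)+h\big),\qquad
\underline f_j(x')=\pi\big(z(x',-\omega(t_j)+h,t_j)-h\big),
\]
and extend both functions by zero. By (Z1), $\underline f_j\le\overline f_j$. Define also
\[
Y(\omega)=\int_{|x'|\le1/2}\pi\big(z^\omega(x',-\omega(t_j),t_j)\big)\,\dif x' .
\]
Let $k$ vanish up to $t_{j-1}$, increase linearly to $h$ on $[t_{j-1},t_j]$ and be constant afterwards. By (Z2),
\[
Y(\omega-k)\le\int\underline f_j\,\dif x'\le\int\overline f_j\,\dif x'\le Y(\omega+k).
\]
Conditionally on $\F_{t_{j-1}}$, the laws of $\omega+k$ and $\omega-k$ have total variation distance at most $Ch(t_j-t_{j-1})^{-1/2}$, by the Cameron--Martin theorem. Since $|Y|\le C\eps$, Markov's inequality gives
\[
\Prob\Big(\int(\overline f_j-\underline f_j)\,\dif x'>\eps^{9/8}\,\Big|\,\F_{t_{j-1}}\Big)\le C\sqrt m\,\eps^{1/8-\mu/2}\le\eps^{1/10}.
\]
The event on the left belongs to $\F_{t_j}$. Hence, outside an event of probability $\eps^m$, there is an index $j$ with
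\begin{equation}\label{eq:gap}
\int(\overline f_j-\underline f_j)\,\dif x'\le\eps^{9/8}.
\end{equation}
For the rest of the proof we fix a path in $G$ and such an index.

{\em Step 3: Bounds away from the front.} Put $a=-\omega(t_j)$. By \eqref{eq:strip} the truncation is inactive, so $\underline f_j\le w(\cdot,t_j)\le\overline f_j$ for $|x'|\le1/2$ and $|x_d-a|\le h$. Let $t_*=t_j+\tau_*$, $g_1=P'_{\tau_*}\underline f_j$ and $g_2=P'_{\tau_*}\overline f_j$. Then $|\nabla g_i|\le C\eps^{2/3}$, and \eqref{eq:box} with $R=h/2$ gives
\begin{equation}\label{eq:near}
g_1-\eps^2\le w(\cdot,t_*)\le g_2+\eps^2\qquad\text{for }|x'|\le1/4,\ |x_d-a|\le h/2 .
\end{equation}
We claim that
\begin{equation}\label{eq:far}
g_1-C\eps^{4/3}\le w(\cdot,t_*)\le g_2+C\eps^{4/3}\qquad\text{for }|x'|,|x_d|\le1/10 .
\end{equation}
By symmetry let $z(x,t_*)\ge0$. Then $x_d\ge a-h/2$ by \eqref{eq:strip}, and the upper bound follows from \eqref{eq:near} and monotonicity.

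For the lower bound let $q$ be a point of $\Gamma_{t_*}$ nearest to $x$. Since $|x-q|=z(x,t_*)\le1/8$, estimate \eqref{eq:strip} applies at $q$ and shows that $q$ lies in the region of \eqref{eq:near}. Thus the function $\psi(x)=x_d+\omega(t_*)+g_1(x')-\eps^2$ satisfies $\psi(q)\le z(q,t_*)=0$. Its Lipschitz constant is at most $1+C\eps^{4/3}$. Therefore $\psi(x)\le z(x,t_*)+C\eps^{4/3}$, which proves \eqref{eq:far}.

{\em Step 4: Conclusion.} We apply \eqref{eq:box} at time $t_*$ with $a=0$ and $R=1/20$. On $B_{1/20}\times[T/2,4T]$ this gives
\[
P'_{t-t_j}\underline f_j-C\eps^{4/3}\le w(\cdot,t)\le P'_{t-t_j}\overline f_j+C\eps^{4/3}.
\]
As $t-t_j\ge T/4$, the two heat flows differ by at most $CT^{-N/2}\eps^{9/8}$, by \eqref{eq:gap}. The assertion follows with $f(\cdot,t)=P'_{t-t_j}\overline f_j$.
\end{proof}

\subsection{Identification of the classical solution}

The next lemma is deterministic. A caloric polynomial will mean a function $Q(x,t)=Q_0(x)+t\,\Delta Q_0$ with $Q_0$ a polynomial of degree at most two.

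\begin{lemma}\label{lem:smooth}
Let $z$ be admissible, let $\omega$ be locally H\"older continuous of every order below $1/2$, and let $O\subset\R^d\times(0,\infty)$ be open and bounded. Suppose that there are $\gamma\in(0,1)$ and $\Lambda,\varrho_0>0$ with the following property. For every zero $X\in O$ of $z$ there is a caloric polynomial $Q_X$ with coefficients bounded by $\Lambda$, with $|\nabla Q_X(X)|=1$ and with
\begin{equation}\label{eq:jet}
|y(X')-Q_X(X')|\le\Lambda\|X'-X\|^{2+\gamma}\qquad\text{for }\|X'-X\|\le\varrho_0 .
\end{equation}
Then all points of $\Gamma\cap O$ are regular.
\end{lemma}

\begin{proof}
By \eqref{eq:jet}, $z$ vanishes and is continuous at every point of $\Gamma\cap O$. We work in a small neighborhood of such a point.

Fix $t$. By \eqref{eq:jet}, the polynomials $Q_{(p,t)}(\cdot,t)+\omega(t)$, $p\in\Gamma_t$, satisfy the hypotheses of Whitney's extension theorem in $C^{2,\gamma}$. They have unit gradient at $p$. Hence, in a cylinder of fixed size about each $p$, the set $\Gamma_t$ is contained in a graph with bounded $C^{2,\gamma}$ norm. By \eqref{eq:jet}, $z$ has opposite signs at the two ends of the cylinder, so $\Gamma_t$ is the whole graph.

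Therefore $z(\cdot,t)$ is bounded in $C^{2,\gamma}$ in a tubular neighborhood of fixed width. Let $\kappa(x,t)$ be the mean curvature at the point $p\in\Gamma_t$ nearest to $x$. Then $\kappa(x,t)=\Delta z(p,t)=\partial_tQ_{(p,t)}$. By the formula for the curvatures of parallel hypersurfaces, $\kappa(x,t)$ equals the right-hand side of \eqref{eq:classical}.

Now let $t'=t+\tau$ with $\tau$ small and of either sign. Put $\ell=C_1(|\tau|^{1/2}+\osc\omega)$, where the oscillation is taken between $t$ and $t'$ and $C_1$ is large. Then $\ell^{2+\gamma}=o(\tau)$ uniformly. If $|z(x,t)|\le\ell$, then \eqref{eq:jet} at $(p,t)$ gives
\[
y(x,t')-y(x,t)=\kappa(x,t)\tau+o(\tau).
\]
If $|z(x,t')|\le\ell$, the same holds with $\kappa(x,t')$.

Otherwise $z(x,t)$ and $z(x,t')$ have the same sign by (Z3), say positive. Let $p'=p-(\omega(t')-\omega(t))\nabla z(p,t)$. By \eqref{eq:jet}, $z(p',t')=\kappa(x,t)\tau+o(\tau)$. Since $|x-p'|=z(x,t)+\omega(t')-\omega(t)$, the Lipschitz bound yields
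\[
y(x,t')-y(x,t)\le\kappa(x,t)\tau+o(\tau).
\]
Exchanging $t$ and $t'$ gives the lower bound $\kappa(x,t')\tau+o(\tau)$.

So in all cases the difference quotient of $y$ lies between $\kappa(x,t)$ and $\kappa(x,t')$, up to $o(1)$. Thus $y$ is Lipschitz in time, and by interpolation $\D^2y$ is H\"older continuous in space and time. Then $\kappa$ is continuous and \eqref{eq:classical} holds. Near the front, \eqref{eq:classical} is a uniformly parabolic equation for $y$, smooth in $(y,\D^2y)$ and H\"older continuous in $t$. Schauder estimates for spatial difference quotients give all spatial derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
By scaling let $R=1$. We may assume that $r$ is small depending on $N,\sigma,m$. Put
\[
\beta=1/100,\qquad T(\rho)=\rho^{2+\mu(1-\beta^2)},\qquad\text{so that}\quad\rho^{2+\mu}\le T(\rho)\le\rho^{2+\mu/2}.
\]
Define $\rho_0$ by $T(\rho_0)=r^2$, and let $\rho_{k+1}=\rho_k^{1+\beta}$ and $T_k=T(\rho_k)$. Then $r^{1-\mu/5}\le\rho_0\le r^{1/2}$. We say that $(x,t)$ is $\rho$-flat if for some unit vector $\hat e$
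\[
|z(x+v,t)-\hat e\cdot v|\le\rho^{2-\beta^2}\qquad\text{for }|v|\le\rho .
\]
The hypothesis and (Z1) give $|z(x,0)-e\cdot x|\le r^2+|x|^2/2$. Hence the origin is $\rho_0$-flat.

{\em Step 1: The exceptional event.} Fix $(x,t)$ and $\rho$. We restart at time $t$, rescale, and apply Proposition \ref{prop:step} with $\eps=\rho^{1-\beta^2}$. Outside an event whose probability is smaller than any prescribed power of $\rho$, the following holds. If $(x,t)$ is $\rho$-flat, there is a caloric function $\phi$ such that on $U=B_{\rho/20}(x)\times[t+T(\rho)/2,t+4T(\rho)]$
\begin{equation}\label{eq:phi}
|y-\phi|\le\rho^{2+9\beta},\qquad\big||\nabla\phi|-1\big|\le\rho^{3/2},\qquad
|\D^i\partial_t^l\phi|\le C\rho^{2-\beta^2}T(\rho)^{-i/2-l}
\end{equation}
for $2\le i+2l\le4$. The last two bounds follow from interior estimates for the function $f$ in Proposition \ref{prop:step}, since $\nabla f$ is orthogonal to $\hat e$.

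We require this implication for all $k\ge0$, for $\rho=\rho_k$ and for all $(x,t)$ in the grid
\[
\mathcal G_k=\rho_k^3\,\mathbb Z^{d+1}\cap\big(B_1\times[0,1]\big).
\]
We also require $|\omega(t)-\omega(t')|\le|t-t'|^{1/2-\mu/10}$ on $[0,4T_0]$. Since $\#\mathcal G_k\le C\rho_k^{-3(d+1)}$, all of this holds outside an event of probability $Cr^m$.

{\em Step 2: Iteration.} Let $X=(x,t)$ be a zero of $z$ in $O=B_{\rho_0/40}\times(\frac34T_0,3T_0)$. We claim that for every $k$ there is a $\rho_k$-flat point $(x_k,t_k)\in\mathcal G_k$ with
\[
|x-x_k|\le\rho_k/40,\qquad\tfrac34T_k\le t-t_k\le3T_k .
\]
For $k=0$ take the origin. Given $(x_k,t_k)$, let $\phi_k$ and $U_k$ be as in \eqref{eq:phi}. The set $U_k$ contains the parabolic ball of radius $2\rho_{k+1}$ about $X$. Choose a grid time $t_{k+1}$ with $t-t_{k+1}\in[T_{k+1},2T_{k+1}]$. Then
\[
|z(x,t_{k+1})|\le(2T_{k+1})^{1/2-\mu/10}+2\rho_k^{2+9\beta}+CT_{k+1}\rho_k^{-\beta^2-\mu}\le\rho_{k+1}/80 .
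\]
By (Z1) there is a grid point $x_{k+1}$ with $|x-x_{k+1}|\le\rho_{k+1}/40$ and $|z(x_{k+1},t_{k+1})|\le\rho_{k+1}^2$. Let $\hat e$ be the direction of $\nabla\phi_k(x_{k+1},t_{k+1})$. For $|v|\le\rho_{k+1}$, Taylor's formula and \eqref{eq:phi} give
\[
|z(x_{k+1}+v,t_{k+1})-\hat e\cdot v|\le C\rho_{k+1}^2\rho_k^{-\beta^2-\mu}\le\rho_{k+1}^{2-\beta^2},
\]
because $\mu<\beta^3$. This proves the claim.

{\em Step 3: Expansion at $X$.} Let $Q_k$ be the Taylor polynomial of $\phi_k$ at $X$ of order two in space and one in time. It is caloric. If $\rho_k^{1+4\beta}\le\varrho\le\rho_k^{1+\beta}$, then on the parabolic ball of radius $\varrho$ about $X$
\[
|y-Q_k|\le\rho_k^{2+9\beta}+C\varrho^3\rho_k^{-1-\beta^2-2\mu}\le\varrho^{2+\beta/2}.
\]
These ranges of $\varrho$ cover $(0,\rho_1]$. Comparing the polynomials that belong to $\varrho$ and $\varrho/2$, we see that the $Q_k$ converge to a caloric polynomial $Q_X$ which satisfies \eqref{eq:jet} with $\gamma=\beta/2$. All bounds are uniform in $X$, and $|\nabla Q_X(X)|=1$ by \eqref{eq:phi}. Lemma \ref{lem:smooth} shows that $\Sigma\cap O=\emptyset$. The theorem follows with $\alpha=\mu/6$.
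\end{proof}

\subsection{Normal rays}

We return to the flow on $\T$. For $p\in M_t$ define
\[
a_\pm(p)=\sup\{a>0:\ z(p\pm a\nu(p),t)=\pm a\}\in(0,\infty).
\]
The rays $\{p+\lambda\nu(p):-a_-(p)<\lambda<a_+(p)\}$ are pairwise disjoint. We show that they cover almost all of $\T$.

\begin{prop}\label{prop:rays}
For almost every $(\omega,x,t)$ with $z(x,t)$ finite, we have $z(x,t)\neq0$, the point $x$ lies on the ray of some $p\in M_t$, and
\begin{equation}\label{eq:velocity}
\liminf_{\tau\downarrow0}\ \sgn z(x,t)\Big(\frac{y(x,t+\tau)-y(x,t)}{\tau}-\kappa(p,t)\Big)\ge0 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:anti}, $z\ne0$ almost everywhere. By reflection it suffices to treat points with $z(x,t)<0$.

{\em Step 1: Two properties of almost all points.} The function $\psi(x)=\max_{q\in\Gamma_t}(x\cdot q-|q|^2/2)$ is convex on $\R^d$ and at most $|x|^2/2$. By Alexandrov's theorem, for almost every $x$ there is $\Lambda>1$ with
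\[
\psi(x+v)\le\psi(x)+p\cdot v+\Lambda|v|^2/2\qquad\text{for all }v,
\]
where $p=\nabla\psi(x)$ is the unique point of $\Gamma_t$ nearest to $x$. Taking $v=(q-p)/\Lambda$ with $q\in\Gamma_t$, we get $2(x-p)\cdot(q-p)\le(1-1/\Lambda)|q-p|^2$. This means that $p$ is also nearest to
\[
x^*=p+\frac{\Lambda}{\Lambda-1}(x-p).
\]

Next fix $\omega$ and $x$. By (Z3), every time $t$ with $-\infty<z(x,t)<0$, with at most one exception, is the left endpoint of an interval on which $y(x,\cdot)$ is finite and monotone up to a linear function. Countably many of these intervals cover all such times. By Lebesgue's theorem,
\begin{equation}\label{eq:dini}
\limsup_{\tau\downarrow0}\ \tau^{-1}|y(x,t+\tau)-y(x,t)|<\infty
\end{equation}
for almost all of them.

{\em Step 2: Location of the nearest points.} Fix $x$, $t$ and $\omega|_{[0,t]}$ such that $x^*$ exists and \eqref{eq:dini} holds almost surely. We restart at $t$ and translate so that $p=0$, $x=\ell e$ and $x^*=\ell^*e$, with $|e|=1$ and $\ell^*>\ell>0$. By Blumenthal's zero-one law the limit superior in \eqref{eq:dini} is almost surely constant. Hence there is a deterministic $b$ such that the events
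\[
G_\tau=\big\{|y(x,\tau)+\ell|\le b\tau,\ \sup\nolimits_{[0,\tau]}|\omega|\le\tau^{1/4}\big\}
\]
almost surely occur for all small $\tau$.

Let $\tau$ be small and $\omega\in G_\tau$. Let $q\in\Gamma_\tau$ be nearest to $x$, and put $e'=(x-q)/|x-q|$. Then $|x-q|=\ell-\omega(\tau)+O(\tau)$, and (Z3) at $x^*$ gives $|x^*-q|\ge\ell^*-\omega(\tau)-O(\tau)$. Since
\[
|x^*-q|^2=(|x-q|+\ell^*-\ell)^2-|x-q|(\ell^*-\ell)|e-e'|^2,
\]
we obtain, with $C_1$ depending only on $N,b,\ell,\ell^*$,
\begin{equation}\label{eq:foot}
|e-e'|+|q-\omega(\tau)e|\le C_1\sqrt\tau .
\end{equation}

{\em Step 3: The nearest points become regular.} Fix a large $K$ and put $h=K\sqrt\tau$. Let $k$ increase linearly from $0$ to $h$ on $[0,\tau]$ and be constant afterwards. Its Cameron--Martin norm does not depend on $\tau$. Therefore the $\F_\tau$-measurable event $\{\omega\in G_\tau,\ \omega-k\in G_\tau\}$ has probability tending to one as $\tau\to0$.

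On this event take $q,e'$ as in Step 2, but for the path $\omega-k$, and put $o=q+he'$. By \eqref{eq:foot}, $|o-\omega(\tau)e|\le C_1\sqrt\tau$ once $h\le1$. By (Z2),
\[
z^\omega(o-he',\tau)=z^\omega(q,\tau)\ge h .
\]
The definition of $G_\tau$ gives $z^\omega(x,\tau)\le-|x-q|+h+2b\tau$. Hence, by (Z1),
\[
z^\omega(o+he',\tau)\le-h+2b\tau .
\]
For small $\tau$ we can thus apply Theorem \ref{thm:eps} at $(o,\tau)$ with $R=h$ and $r=\sqrt\tau$. With conditional probability at least $1-C/K$, the set $\Sigma_{2\tau}$ does not meet the ball of radius $K^\alpha\sqrt\tau$ about $o$.

On $G_{2\tau}$, by \eqref{eq:foot}, all points of $\Gamma_{2\tau}$ nearest to $x$ lie within distance $2C_1\sqrt{2\tau}+|\omega(2\tau)-\omega(\tau)|$ of $o$. Letting $\tau\to0$ and then $K\to\infty$, we find that these points are regular with probability tending to one.

{\em Step 4: Conclusion.} In the original coordinates, let $g(x,t)$ be the probability that $-\infty<z(x,t)<0$ and that some point of $\Gamma_t$ nearest to $x$ is singular. By Step 3, (Z1) and (Z3), $g(x,t+2\tau)\to0$ as $\tau\to0$ for almost every $(x,t)$. Translations are continuous in $L^1_{\rm loc}$, so $g=0$ almost everywhere. Together with Step 1 this shows that $x$ lies on the ray of a point $p\in M_t$.

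Finally, let $q\in\Gamma_{t+\tau}$ be nearest to $x$. By \eqref{eq:foot}, $q\to p$ as $\tau\to0$. Since $(p,t)$ is regular,
\[
0=z(q,t+\tau)=z(q,t)+\omega(t+\tau)-\omega(t)+\kappa(p,t)\tau+o(\tau).
\]
Inserting this into $z(x,t+\tau)=-|x-q|\le z(x,t)-z(q,t)$ gives \eqref{eq:velocity}.
\end{proof}

\section{Curvature estimates}\label{sec:est}

\subsection{An It\^o inequality}

Let $\kappa_1,\dots,\kappa_N$ be the eigenvalues of $\D^2z$ on the tangent space at $p\in M_t$, and let $J(\lambda)=\prod_i(1+\lambda\kappa_i)$. All factors are positive for $-a_-<\lambda<a_+$. By Proposition \ref{prop:rays} and the area formula, for almost every $(\omega,t)$ with $z$ finite and all $F\ge0$,
\begin{equation}\label{eq:area}
\int_\T F\,\dif x=\int_{M_t}\int_{-a_-}^{a_+}F(p+\lambda\nu)J(\lambda)\,\dif\lambda\,\dif\Ha^N(p).
\end{equation}
Take $F=(2\delta)^{-1}\ind_{\{|z|\le\delta\}}$ and let $\delta\to0$. Fatou's lemma and Lemma \ref{lem:anti} give
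\begin{equation}\label{eq:areabound}
\E\,\Ha^N(M_t)\le C|\T|\,t^{-1/2}\qquad\text{for almost every }t .
\end{equation}
For $R>0$ and $t_0\ge0$ we put
\[
\A_R=\frac1R\,\E\int_\T e^{-|z(x,t_0)|/R}\,\dif x .
\]
In both cases (a) and (b) of Theorem \ref{thm:main}, and for any $\sigma$,
\begin{equation}\label{eq:AR}
\sup_{R>0}\A_R<\infty,\qquad\limsup_{R\to0}\A_R\le C\A .
\end{equation}
In case (a) this follows from Lemma \ref{lem:anti}, and in case (b) from the smoothness of $\partial E_0$. On $M_t$ we define
\[
I_\pm=\int_0^{a_\pm/R}e^{-\lambda}J(\pm R\lambda)\,\dif\lambda,\qquad
\Psi_R=-2s+(s-R\kappa)I_++(s+R\kappa)I_- .
\]

\begin{prop}\label{prop:ito}
For all $\sigma,R>0$ and $0\le t_0<T<\infty$,
\[
\E\int_{t_0}^T\!\!\int_{M_t}\Psi_R\,\dif\Ha^N\dif t\ge-R^2\A_R .
\]
\end{prop}

\begin{proof}
By scaling let $R=1$. Take a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and put
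\[
\theta(\lambda)=\int_{|\lambda|}^\infty\chi(\xi/\delta)e^{-\xi}\,\dif\xi,\qquad\Phi(t)=\E\int_\T\theta(z(x,t))\,\dif x .
\]
The function $\theta$ and its derivatives are set to zero at $\pm\infty$.

{\em Step 1: The inequality for $\theta$.} Write $z=z(x,t)$ and $\omega_\tau=\omega(t+\tau)-\omega(t)$. We split
\[
\theta(z(x,t+\tau))-\theta(z)=\big[\theta(z+\omega_\tau)-\theta(z)\big]+\big[\theta(z(x,t+\tau))-\theta(z+\omega_\tau)\big].
\]
By independence, the first bracket has expectation $s\tau\,\E\theta''(z)+o(\tau)$, uniformly in $(x,t)$.

In the second bracket we may discard the event $\osc_{[t,t+\tau]}\omega>\delta/8$, which has probability $o(\tau)$. On its complement the bracket is at most $C_\delta\tau$. For $|z|\le\delta/2$ this holds because $\theta(z+\omega_\tau)=\max\theta$, and otherwise it follows from \eqref{eq:ball}. In particular $\Phi(t+\tau)\le\Phi(t)+C_\delta\tau$ for small $\tau$. Since $\Phi\ge0$, we deduce
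\[
\frac1\tau\int_{t_0}^T\big(\Phi(t+\tau)-\Phi(t)\big)\,\dif t\ge-\Phi(t_0)-C_\delta\tau .
\]
By \eqref{eq:velocity}, the second bracket divided by $\tau$ has limit superior at most $\theta'(z)\kappa(p,t)$ almost everywhere. This function is bounded above, since $1+z\kappa_i>0$. Fatou's lemma and \eqref{eq:area} now give
\begin{equation}\label{eq:delta}
-\A_1\le\E\int_{t_0}^T\!\!\int_{M_t}\Psi^\delta\,\dif\Ha^N\dif t,\qquad
\Psi^\delta=\int_{-a_-}^{a_+}(\kappa\theta'+s\theta'')J\,\dif\lambda .
\end{equation}

{\em Step 2: The limit $\delta\to0$.} Since $a_\pm>0$, we have $\Psi^\delta\to\Psi_1$ pointwise. In view of \eqref{eq:areabound} and Fatou's lemma, it suffices to bound $\Psi^\delta$ from above by a constant. Replacing $\lambda$ by $-\lambda$ if necessary, we assume $\kappa\ge0$. If $N=1$, we add a curvature $\kappa_2=0$. Concavity gives
\begin{equation}\label{eq:HK}
J(\lambda)\le(1+\lambda\kappa/n)^n\le e^{\lambda\kappa},\qquad
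\frac{J'(\lambda)}{J(\lambda)}\le\frac{\kappa}{1+\lambda\kappa/n}\quad\text{if }\lambda>0 .
\end{equation}
Also $J'\ge0$ for $\lambda<0$, since $J'/J$ is nonincreasing. The boundary terms in an integration by parts are nonpositive, so
\[
\Psi^\delta\le\int_{-a_-}^{a_+}\theta'(\kappa J-sJ')\,\dif\lambda .
\]
The part $\lambda<0$ contributes at most $\int_{-\infty}^0\kappa e^{\lambda\kappa}\dif\lambda\le1$. For $\lambda>0$ the integrand is positive only if $1+\lambda\kappa/n<s$, and then it is at most $s^{n+1}\kappa$. Hence $\Psi^\delta\le1+ns^{n+2}$.
\end{proof}

\begin{lemma}\label{lem:ray}
Let $S_R=\{p\in M_t:\min\{a_+,a_-\}<R\}$. For every $s>0$,
\begin{equation}\label{eq:ray1}
\Psi_R\le C\min\{R^2\kappa^2,1\}-c\,(I_++I_-)\ind_{S_R}.
\end{equation}
If $1/2<s<n/(n-1)$, then in addition
\begin{equation}\label{eq:ray2}
\Psi_R\le-c\min\{R^2\kappa^2,1\}.
\end{equation}
\end{lemma}

\begin{proof}
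As before let $R=1$ and $\kappa\ge0$.

Suppose first that $\kappa>s$. By \eqref{eq:HK}, $I_-\le1/(1+\kappa)$, and therefore
\[
\Psi_1\le\max\{s,1\}-2s-(\kappa-s)I_+ .
\]
This gives \eqref{eq:ray2} for $s>1/2$. It also gives \eqref{eq:ray1}, because $I_-\le1$, and $I_+\le C$ if $\kappa\le2s$.

Now let $\kappa\le s$. Then $I_\pm\le C$, and both coefficients $s\pm\kappa$ are nonnegative. Put $j=1+\lambda\kappa/n$ and $\bar J=j_+^n$. By \eqref{eq:HK}, $\Psi_1$ is at most the value $\bar\Psi$ obtained for $J=\bar J$ and $a_\pm=\infty$. Integrating by parts,
\begin{align*}
\bar\Psi&=\int_\R e^{-|\lambda|}(s\bar J''-\kappa\bar J')\,\dif\lambda
=\kappa^2\int_{\{j>0\}}e^{-|\lambda|}j^{n-2}\Big(s\frac{n-1}n-1-\frac{\lambda\kappa}n\Big)\dif\lambda\\
&\le\kappa^2\Big(s\frac{n-1}n-1\Big)\int_{\{j>0\}}e^{-|\lambda|}j^{n-2}\,\dif\lambda .
\end{align*}
Here we used that $j^{n-2}\ind_{\{j>0\}}$ is nondecreasing in $\lambda$. The last integral lies in $[1,C]$. This proves \eqref{eq:ray2}, and it shows $\bar\Psi\le C\kappa^2$ for every $s$. Hence \eqref{eq:ray1} holds unless $p\in S_1$ and $\kappa\le\frac12\min\{s,1\}$. In that case one of the integrals $I_\pm$ ends before $\lambda=1$, so
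\[
\Psi_1\le\bar\Psi-\frac s2\int_1^{2n}e^{-\lambda}\Big(1-\frac\lambda{2n}\Big)^n\dif\lambda\le C\kappa^2-c .\qedhere
\]
\end{proof}

\subsection{The mean curvature}

\begin{prop}\label{prop:curv}
Under the assumptions of Theorem \ref{thm:main},
\[
\E\int_{t_0}^\infty\!\!\int_{M_t}\kappa^2\,\dif\Ha^N\dif t\le C\A .
\]
\end{prop}

For $1/2<s<n/(n-1)$ we insert \eqref{eq:ray2} into Proposition \ref{prop:ito}, divide by $R^2$ and let $R\to0$, using \eqref{eq:AR}. In the rest of this subsection we treat $0<s\le1$ by a diffuse approximation. For $\eps>0$ let now
\[
\theta(\lambda)=\frac1{2\eps\cosh^2(\lambda/\eps)},\qquad
\gamma(\lambda)=-\frac{\theta'(\lambda)}{\theta(\lambda)}=\frac2\eps\tanh\frac\lambda\eps .
\]
We consider on $\T$ the following equation of Allen--Cahn type, written for the argument of the transition profile:
\begin{equation}\label{eq:AC}
\dif\zeta=\Big(\Delta\zeta+\frac{1+s}2\,\gamma(\zeta)\big(1-|\nabla\zeta|^2\big)\Big)\dif t+\dif\omega .
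\end{equation}
The initial datum is smooth and $1$-Lipschitz, with $|\zeta(\cdot,0)-\sd_{E_0}-\delta|\le\eps^2$ for a parameter $\delta>0$.

The function $\zeta-\omega$ solves a semilinear heat equation, and $g=|\nabla\zeta|^2$ satisfies
\[
\partial_tg\le\Delta g+(1+s)\gamma'(\zeta)\,g(1-g)-(1+s)\gamma(\zeta)\nabla\zeta\cdot\nabla g .
\]
As in \cite{Ilm93}, the maximum principle gives $\xi:=1-g\ge0$. Hence $\zeta$ is global, and on bounded time intervals its spatial derivatives are bounded uniformly in $\omega$. Since $\gamma$ is increasing and $\xi\ge0$, the function $\zeta+k$ is a subsolution for the path $\omega+k$ whenever $k\ge0$. In particular $\zeta$ satisfies (Z2).

\begin{lemma}\label{lem:energy}
The energy $\mathcal E=\frac12\int_\T\theta(\zeta)(1+g)\,\dif x$ satisfies
\[
\frac{\dif}{\dif t}\E\,\mathcal E=-\E\int_\T\theta(\zeta)\Big[(1-s)\big(\Delta\zeta+\tfrac12\gamma\xi\big)^2+s|\D^2\zeta|^2+\frac s2\gamma'\xi^2\Big]\dif x .
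\]
\end{lemma}

\begin{proof}
Write $a=\Delta\zeta$ and $b=\gamma\xi$. The variational derivative of $\mathcal E$ is $-\theta(a+b/2)$. By It\^o's formula the drift of $\mathcal E$ is
\begin{equation}\label{eq:drift}
-\int\theta\Big(a+\frac b2\Big)\Big(a+\frac{1+s}2b\Big)+\frac s2\int\theta''(1+g).
\end{equation}
We have $a^2-|\D^2\zeta|^2=\diver(a\nabla\zeta-\frac12\nabla g)$. Integration by parts also gives $\int\theta'\nabla\zeta\cdot\nabla g=-\int g(\theta''g+\theta'a)$ and $\int\theta'a=-\int\theta''g$. Therefore
\[
\int\theta\big(a^2-|\D^2\zeta|^2\big)=-\frac32\int\theta'ag-\frac12\int\theta''g^2
=\frac32\int\theta'a\xi+\frac12\int\theta''(1+g-\xi^2).
\]
With $\theta'=-\gamma\theta$ and $\theta''=(\gamma^2-\gamma')\theta$ this becomes
\[
\frac12\int\theta''(1+g)=\int\theta\Big[\Big(a+\frac b2\Big)(a+b)-|\D^2\zeta|^2-\frac12\gamma'\xi^2\Big].
\]
We insert this into \eqref{eq:drift} and note that $a+\frac{1+s}2b-s(a+b)=(1-s)(a+\frac b2)$.
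\end{proof}

The next lemma uses the truncated distance function of Evans, Soner and Souganidis \cite{ESS}.

\begin{lemma}\label{lem:conv}
Fix $\omega$, $\delta$ and a point $X=(x_1,t_1)$. If $u^\omega(X)<-\delta$, then $\limsup_{\eps\to0}\zeta(X)<0$. If $u^\omega(X)>-\delta$, then $\liminf_{\eps\to0}\zeta(X)>0$.
\end{lemma}

\begin{proof}
The two statements are symmetric, so let $u^\omega(X)+\delta=-4\eta<0$. Choose a smooth $\omega'\in\Omega$ with $|\omega'-\omega|\le\eta/2$, and put $k=\omega'-\omega+\eta/2\ge0$. Then $\zeta+k$ is a classical subsolution of \eqref{eq:AC} for the path $\omega'$.

Let $D(\cdot,t)$ be the distance to $\{u^{\omega'}(\cdot,t)+\delta\le-3\eta\}$. By \eqref{eq:stab}, $D(X)=0$, so $D$ is finite up to time $t_1$. Let $\chi$ be smooth and convex, constant near $(-\infty,0]$, with $\chi(a)=a-2\eta$ for $a\ge\eta$. Put $Z=\chi(D)+\sqrt\eps\,t$. For small $\eps$,
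\[
Z(\cdot,0)\ge D(\cdot,0)-2\eta\ge\sd_{E_0}+\delta+\eta\ge\zeta(\cdot,0)+k(0).
\]
We have $(\chi'')^2\le C(1-\chi')$, because $1-\chi'$ is nonnegative with bounded second derivative. Where $\chi'(D)<1$ we have $Z\le-\eta/2$, and so $\gamma(Z)\le-1/\eps$. By \eqref{eq:BSS} and $|\nabla D|=1$ in $\{D>0\}$,
\[
\partial_tZ-\Delta Z-\frac{1+s}2\gamma(Z)(1-|\nabla Z|^2)-\dot\omega'
\ge\sqrt\eps-C\sqrt{1-\chi'}+\frac{1-\chi'}{2\eps}>0
\]
in the viscosity sense, with $C$ independent of $\eps$. This remains true where $\chi(D)$ is minimal, since comparison with balls gives $D(x,t')\le D(x,t)+C\sqrt{t-t'}$ for $t'<t$. The comparison principle yields $\zeta(X)\le Z(X)\le-\eta+\sqrt\eps\,t_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curv} for $s\le1$]
Fix $T>t_0$. By Lemma \ref{lem:conv} and the Borel--Cantelli lemma we can choose $\delta_j\to0$, and then $\eps_j\to0$ sufficiently fast, with the following property. For almost every $(\omega,x,t)$ with $t\le T$, the solutions $\zeta_j$ eventually satisfy $\zeta_j>\eps_j$ if $x\in E_t$ and $\zeta_j<-\eps_j$ if $x\notin E_t$.

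Moreover $\E\,\mathcal E(t_0)\le C\A$ for large $j$. In case (a) this follows from Lemma \ref{lem:anti}, applied to $\zeta_j$. In case (b) it holds because $\int\theta(\zeta(\cdot,0))\,\dif x$ tends to the area of $\{\sd_{E_0}=-\delta\}$ as $\eps\to0$. Put
\[
F_j=|\D^2\zeta_j|^2+\eps_j^{-2}\xi_j^2+T^{-1},\qquad
\Lambda(t)=\liminf_{j\to\infty}\frac1{\eps_j}\int_{\{|\zeta_j|<\eps_j\}}F_j\,\dif x .
\]
Lemma \ref{lem:energy} and Fatou's lemma give $\E\int_{t_0}^T\Lambda\,\dif t\le C\A$. It remains to show $\int_{M_t}\kappa^2\le C\Lambda(t)$ for almost every $(\omega,t)$.

By the coarea formula and Sard's theorem, along a subsequence there are regular values $\lambda_j\in(-\eps_j,\eps_j)$ such that $S_j=\{\zeta_j(\cdot,t)=\lambda_j\}$ satisfies
\[
\int_{S_j}\frac{F_j}{|\nabla\zeta_j|}\,\dif\Ha^N\le\Lambda+o(1).
\]
In particular the areas of $S_j$ are bounded. The mean curvature $H_j$ of $S_j$ satisfies $|H_j|\le\sqrt N|\D^2\zeta_j|/|\nabla\zeta_j|$. So on $\{|\nabla\zeta_j|\ge1/2\}$ the integral of $H_j^2$ is at most $C\Lambda+o(1)$. On the rest of $S_j$ we have $\xi_j\ge3/4$, hence $|H_j|\le C\eps_jF_j/|\nabla\zeta_j|$, and the integral of $|H_j|$ tends to zero.

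Integral varifolds with bounded mass and bounded first variation form a compact set \cite[6.4]{All}. Thus a subsequence of $S_j$ converges to an integral varifold $V$. By the preceding bounds its first variation is given by a mean curvature vector $H_V$ with $\int|H_V|^2\dif\|V\|\le C\Lambda$. Since $\{\zeta_j>\lambda_j\}\to E_t$ in $L^1$, lower semicontinuity of the perimeter shows that $\|V\|$ dominates the area measure of $M_t$.

By \cite[Theorem 1]{Men}, an integral varifold of locally bounded first variation is almost covered by countably many $C^2$ submanifolds, whose mean curvature vectors agree with $H_V$ almost everywhere. Two $C^2$ hypersurfaces have the same mean curvature vector almost everywhere on their intersection. Hence $|H_V|=|\kappa|$ almost everywhere on $M_t$, which completes the proof.
\end{proof}

\section{Size of the singular set}\label{sec:size}

\subsection{The covering argument}

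Let $\Rc(x,t)$ be the supremum of all $R\ge0$ for which at least one of the following holds:
\begin{itemize}
\item $|z(x,t)|\ge R$;
\item there are a point $p\in\Gamma_t$ nearest to $x$ and a unit vector $e$ with $z(p\pm Re,t)=\pm R$.
\end{itemize}
This random variable is $\F_t$-measurable. On the ray of $p\in M_t$ it equals the larger of $|z|$ and $\min\{a_+,a_-\}$. Fix $T\in(t_0,\infty)$ and put
\[
\mathcal V(R)=\E\,\big|\{(x,t)\in\T\times[t_0,T]:\Rc(x,t)<R\}\big| .
\]
By \eqref{eq:area}, $|\{\Rc(\cdot,t)<R\}|\le3R\int_{S_R}(I_++I_-)\,\dif\Ha^N$. Proposition \ref{prop:ito} and \eqref{eq:ray1} therefore give, for every $\sigma>0$,
\begin{equation}\label{eq:V}
\mathcal V(R)\le CR^3\A_R+CR\,\E\int_{t_0}^T\!\!\int_{M_t}\min\{R^2\kappa^2,1\}\,\dif\Ha^N\dif t .
\end{equation}

Let $\mathcal N_r$ be the largest number of points of $\Sigma\cap\{t_0+2r^2\le t\le T\}$ with mutual parabolic distances at least $2r$. This set is covered by $\mathcal N_r$ parabolic balls of radius $2r$.

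\begin{lemma}\label{lem:cover}
For every $\sigma>0$ and $r<L/4$,
\[
\E\,\mathcal N_r\le Cr^{-N-3}\sum_{j\ge0}2^{-4j}\,\mathcal V(2^jr).
\]
\end{lemma}

\begin{proof}
Let $G_{x,t}$ be the event that $\Sigma$ meets $B_r(x)\times[t+r^2,t+2r^2]$. We claim that
\begin{equation}\label{eq:cond}
\Prob(G_{x,t}\,|\,\F_t)\le C\min\{1,r/\Rc(x,t)\}^4 .
\end{equation}
Let $R<\Rc(x,t)$ with $R/r$ large, and put $\varrho=r(R/r)^\alpha$. Suppose first that $|z(x,t)|\ge\varrho/2$. By (Z1) and (Z3), $G_{x,t}$ then requires $\osc_{[t,t+3r^2]}\omega>\varrho/8$, which has probability at most $C\exp(-c(R/r)^{2\alpha})$. If $|z(x,t)|<\varrho/2$, the second alternative in the definition of $\Rc$ holds, and $B_r(x)\subset B_\varrho(p)$. In this case Theorem \ref{thm:eps} with $m=4$ gives \eqref{eq:cond}.

If $(x_i,t_i)$ are the points counted by $\mathcal N_r$, then the cylinders $B_r(x_i)\times[t_i-2r^2,t_i-r^2]$ are disjoint. The event $G_{x,t}$ occurs for every $(x,t)$ in these cylinders. The lemma follows by integrating \eqref{eq:cond} over $\Omega\times\T\times[t_0,T]$.
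\end{proof}

Each covering ball meets a time interval of length $8r^2$. Hence, along any sequence $r\to0$ and for $k\ge2$, Fatou's lemma gives
\begin{equation}\label{eq:haus}
\Pa^k\big(\Sigma\cap\{t_0<t\le T\}\big)+\int_{t_0}^T\Ha^{k-2}(\Sigma_t)\,\dif t\le C\liminf_{r\to0}r^k\mathcal N_r .
\end{equation}
For $k=1$ the same holds without the second term.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:V}, \eqref{eq:AR} and Proposition \ref{prop:curv}, the function $R^{-3}\mathcal V(R)$ is bounded, and its limit superior at $0$ is at most $C\A$. Lemma \ref{lem:cover} then gives
\begin{equation}\label{eq:Nr}
\limsup_{r\to0}r^N\,\E\,\mathcal N_r\le C\A .
\end{equation}
We apply \eqref{eq:haus} with $k=N$, use Fatou's lemma and let $T\to\infty$. Together with Proposition \ref{prop:curv} this proves \eqref{eq:main}. The almost sure statements follow from case (a) as $t_0\to0$.
\end{proof}

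\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $t_0>0$. By \eqref{eq:V}, \eqref{eq:areabound} and dominated convergence, $\mathcal V(R)/R\to0$ as $R\to0$. This quotient is also bounded, since $\mathcal V\le|\T|\,T$. Lemma \ref{lem:cover} gives $r^{N+2}\E\,\mathcal N_r\to0$, and we conclude by \eqref{eq:haus} with $k=N+2$.
\end{proof}

\subsection{Two-dimensional surfaces}

Let $N=2$, $0<\sigma<2$ and $0<t_0<T$. From now on constants may also depend on $t_0$ and $L$. Define
\[
X_r(t)=\sum_{j\ge0}2^{-j/2}\,(2^{-j}r)^{-3}\,\big|\{\Rc(\cdot,t)<2^{-j}r\}\big| .
\]
Since $\mathcal V(R)\le CR^3$, we have $\E\int_{t_0}^TX_r\,\dif t\le C$ for all $r$. We measure the persistence of the singular points at time $t$ by
\[
\phi_r(t)=\sup_{x\in\Sigma_t}\ r^{-2}\big|\{t'\in[t,t+8r^2]:\Sigma_{t'}\cap B_{4r}(x)\ne\emptyset\}\big|,
\]
with $\sup\emptyset=0$.

\begin{lemma}\label{lem:persist}
For almost every $(\omega,t)$ we have $\E[\phi_r(t)\,|\,\F_t]\to0$ along every sequence $r\to0$ on which $X_r(t)$ is bounded.
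\end{lemma}

\begin{proof}
By Theorem \ref{thm:main} and \eqref{eq:areabound}, for almost every $(\omega,t)$ the set $\Sigma_t$ is finite, $M_t$ has finite area, and $\kappa\in L^2(M_t)$. We restart at $t$. By Blumenthal's law, $\Sigma_t$ is then almost surely equal to a fixed finite set. It suffices to consider one of its points, say $0$. If $z(0,t)\ne0$, the assertion follows from (Z1) and (Z3). So let $z(0,t)=0$.

{\em Step 1: Tangent cones.} The identity $\int_{M_t}\diver_{M_t}Y=\int_{M_t}\kappa\,\nu\cdot Y$ holds for smooth fields $Y$ supported near $0$ with $Y(0)=0$. Indeed, cutting $Y$ off in $B_\delta$ produces an error of order $\Ha^2(M_t\cap B_\delta)$. Take $Y=x/(|x|^2+\varrho^2)^{1/2}$ near $0$ and let $\varrho\to0$. This shows that $|x|^{-1}$ is integrable on $M_t$ near $0$. Hence $\Ha^2(M_t\cap B_\delta)=o(\delta)$, and the restriction $Y(0)=0$ can be dropped.

Thus $M_t$ defines an integral varifold with square integrable mean curvature. By the monotonicity formula for such varifolds \cite[Appendix A]{KS}, its rescalings about $0$ subconverge to a stationary integral cone, and the supports converge locally in the Hausdorff distance. Passing to a subsequence, $r^{-1}z(r\,\cdot,t)$ converges locally uniformly to a function $z_\infty$ with $|z_\infty|=\dist(\cdot,\mathcal C)$. Here $\mathcal C$ is either $\{0\}$ or the support of such a cone. In the second case $\mathcal C\cap\partial B_1$ is a finite network of geodesic arcs, balanced at its vertices \cite{AA}.

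{\em Step 2: There are no junctions.} If the network is not a great circle, it has a vertex where at least three arcs meet. By the balancing condition, all angles between neighboring arcs are smaller than $\pi$. Let $\ell$ be a segment of the ray through this vertex, away from $0$. There is $c_1\in(0,1)$ such that, for small $\delta$, every ball of radius $\delta$ disjoint from $\mathcal C$ has distance at least $4c_1\delta$ from $\ell$.

For small $r$ it follows that $\Rc(x,t)\le\delta r$ whenever $\dist(x,r\ell)\le c_1\delta r$. These points have volume at least $c_2\delta^2r^3$, with $c_2>0$ independent of $\delta$. Hence $\liminf X_r(t)\ge c_3\delta^{-1/2}$ for all small dyadic $\delta$. This contradicts the boundedness of $X_r(t)$. Therefore $\mathcal C$ is a plane or a point. After a rotation and possibly a reflection, either $z_\infty=x_3$ or $z_\infty\le-|x_3|$.

{\em Step 3: The singularity disappears.} We rescale the restarted family by $r$ and denote it again by $z$. It suffices to show $\Prob(\Sigma_\tau\cap B_4\ne\emptyset)\to0$ for each $\tau\in(0,8]$. If $z_\infty=x_3$, this follows from Theorem \ref{thm:eps}, with $\sqrt\tau$ in place of $r$ and with $R$ arbitrarily large.

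Let $z_\infty\le-|x_3|$. Fix a large $\Lambda$ and assume $|\omega|\le\Lambda/20$ on $[0,9]$. We apply (Z3) at the points $(x',\pm\Lambda)$, $|x'|\le\Lambda$, and then the Lipschitz bound. For small $r$ we obtain
\[
z(x,\tau')\le\omega(\tau')+C/\Lambda\qquad\text{for }x\in B_\Lambda,\ \tau'\le1 .
\]
With probability tending to one as $\Lambda\to\infty$, the right-hand side is negative for some $\tau'\le1/\Lambda$. Then $z(0,\tau')\le-\Lambda$ by (Z1). By (Z3) the front does not enter $B_5$ during $[\tau',9]$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
The set of times with $\Sigma_t=\emptyset$ is open, because $\Sigma$ is closed and $\T$ is compact.

For small $r$ cover $\Sigma\cap\{2t_0\le t\le T\}$ by $\mathcal N_r$ parabolic balls $U$ of radius $2r$. Let $T_U$ be the set of times of the points of $\Sigma\cap U$, and let $\eta>0$. If $t\in T_U$ and $\phi_r(t)\le\eta$, then $|T_U\cap[t,\infty)|\le\eta r^2$. Hence the set of such $t$ has measure at most $\eta r^2$. For every $K>0$ we conclude that
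\begin{align*}
\E\,\big|\{t\in[2t_0,T]:\Sigma_t\ne\emptyset\}\big|
&\le\eta r^2\,\E\,\mathcal N_r+\frac1K\,\E\int_{t_0}^TX_r\,\dif t\\
&\quad+\int_{t_0}^T\Prob\big(X_r(t)\le K,\ \phi_r(t)>\eta\big)\,\dif t .
\end{align*}
As $r\to0$, the last term vanishes by Lemma \ref{lem:persist} and dominated convergence. By \eqref{eq:Nr} the left-hand side is therefore at most $C\eta+C/K$. Since $\eta$, $K$, $t_0$ and $T$ are arbitrary, the theorem is proved.
\end{proof}

\end{document}
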